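\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Stability and instability of Type I singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a closed embedded mean curvature flow is of Type I and its singularities at the first singular time are cylindrical, then the same holds for all nearby flows. The cylinders may have any number of flat directions, and the singular set need not be finite. Schulze and Sesum, who treated isolated neckpinches, expected the Type I condition to be stable whatever the tangent flows are. We show that this is false: for every $n\ge3$ there is an embedded $n$-sphere in $\R^{n+1}$ whose flow is of Type I, and which is a smooth limit of spheres whose flows are of Type II. No such sphere exists in $\R^3$.
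\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge 2$, let $M^n$ be a closed manifold, and consider embeddings $F:M\times[0,T)\to\R^{n+1}$ solving the mean curvature flow
\[
\partial_tF=\vec H .
\]
We write $M_t=F(M,t)$, and $T$ always denotes the first singular time.

A basic question is which features of a singularity survive a small change of $M_0$. Colding and Minicozzi \cite{CM} identified the shrinking spheres and cylinders
\[
\cC_k=\Big\{\mathbb S^{n-k}\big(\sqrt{2(n-k)(-t)}\,\big)\times\R^k\Big\}_{t<0},\qquad 0\le k\le n-1,
\]
as the only stable singularity models. The tangent flow does not determine the rate at which the curvature blows up \cite{AAG,AV}, so the stability of this rate is a separate problem.

\begin{definition}
A point $x\in\R^{n+1}$ is \emph{singular} if $|A|$ is unbounded in every neighborhood of $(x,T)$. It is \emph{cylindrical of type $k$} if some tangent flow at $(x,T)$ is a rotation of $\cC_k$ with multiplicity one. Round points ($k=0$) are included, and for $k=1$ we speak of a \emph{neckpinch}. The point is \emph{locally Type I} if $(T-t)|A|^2$ is bounded near $(x,T)$. The flow is of \emph{Type I} if $(T-t)|A|^2$ is bounded on $M\times[0,T)$, and of \emph{Type II} otherwise.
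\end{definition}

Schulze and Sesum \cite[Theorems 1.4 and 1.8]{SS} proved that if the singular set consists of finitely many Type I neckpinches, then nearby flows have only Type I neckpinches at their first singular time. In the discussion after their Theorem 1.8 they state the expectation that every flow near a Type I flow is again of Type I. The aim of this paper is to test that expectation. Our first result confirms it for all cylindrical singularities, with no assumption on the singular set.

\begin{theorem}\label{thm-stable}
Suppose that $\{M_t\}_{t\in[0,T)}$ is of Type I and that all its singular points are cylindrical. For every $\eps>0$ there are $\delta,\tau>0$ such that, if $\|\bar F_0-F(\cdot,0)\|_{C^2}<\delta$, then the flow $\{\bar M_t\}_{t\in[0,\bar T)}$ starting from $\bar F_0$ has the following properties.
\begin{enumerate}
\item[(i)] $|\bar T-T|<\eps$.
\item[(ii)] It is of Type I, and $(\bar T-t)|A|^2\le \frac12+\eps$ for $T-\tau\le t<\bar T$.
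\item[(iii)] Each of its singular points is cylindrical, and lies within distance $\eps$ of a singular point of $\{M_t\}$ of the same type.
\end{enumerate}
\end{theorem}

The constant $\frac12$ is the value on $\cC_k$, so it is optimal. In two natural classes the hypothesis on the tangent flows is automatic.

\begin{corollary}\label{cor-open}
Suppose that $M_0$ is mean convex, or that $M_0$ is a $2$-sphere in $\R^3$. If its flow is of Type I, then so is the flow of every hypersurface sufficiently close to $M_0$ in $C^2$.
\end{corollary}

Our second result shows that the hypothesis cannot be dropped.

\begin{theorem}\label{thm-unstable}
For every $n\ge3$ there are smooth embeddings $F_0^j, F_0:\mathbb S^n\to\R^{n+1}$ with $F^j_0\to F_0$ in $C^\infty$, such that the flow of $F_0$ is of Type I and the flow of each $F^j_0$ is of Type II. Their first singular times satisfy $\liminf_j T_j>T$.
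\end{theorem}

Thus, for $n\ge2$, the Type I condition is open among embedded spheres $\mathbb S^n\subset\R^{n+1}$ if and only if $n=2$. The tangent flow in Theorem \ref{thm-unstable} is given by $\Sigma\times\R^{n-3}$, where $\Sigma\subset\R^4$ is an asymptotically conical shrinker. Pushing the initial hypersurface outward removes this singularity altogether. The flow then continues smoothly until it reaches a Type II singularity that we have prepared elsewhere.

\begin{remark}
For surfaces in $\R^3$ we do not decide the case of positive genus in which a non-cylindrical tangent flow occurs. The mechanism above is not available there, because one-sided perturbations of a conical shrinker of positive genus lose their genus \cite{CCMS}.
\end{remark}

Theorem \ref{thm-stable} follows from a local statement, Theorem \ref{thm-local}. It also contains the other stability theorem of \cite{SS}, their Theorem 1.3, which concerns neckpinches at which neither side of the neck disappears. Indeed, such neckpinches are always of Type I (Proposition \ref{prop-twosided}).

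Since \cite{SS}, Sun and Xue \cite{SX2} and Choi, Daskalopoulos and Sesum \cite{CDS} have proved, for every $k$, the stability of cylindrical singularities that are nondegenerate in the sense of \cite{SX1}. This means that the rescaled flow bends quadratically in all $k$ flat directions. Such singularities are isolated and of Type I \cite{SX1}, and they are generic in $\R^3$ and for mean convex flows \cite{Sz,DHS}. Theorem \ref{thm-stable} says nothing about these finer asymptotics, but it covers the degenerate and the non-isolated Type I singularities as well. An example is a thin torus of revolution collapsing onto a circle. Continuity of the first singular time was shown for certain mean convex Type I flows by Sonnanburg \cite{So}.

The proof of Theorem \ref{thm-stable} considers the first point at which the flow fails to be almost cylindrical, as in Perelman's canonical neighborhood theorem \cite{Pe}. Its starting point, Proposition \ref{prop-nbhd}, could be deduced from the classification of ancient cylindrical flows by Bamler and Lai \cite{BL}. The Type I bound allows a short direct proof instead.

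For Theorem \ref{thm-unstable} we build on several earlier ideas. Conical shrinkers with $O(p)\times O(q)$ symmetry near an unstable minimal cone were found by Angenent, Ilmanen and Vel\'azquez \cite{AIV} in their work on fattening. Closed flows with a prescribed conical tangent flow were constructed by Lee and Zhao \cite{LZ}. Chen, Lee, Sun and Zhao \cite{CLSZ} treated products with $\R^k$ by rotating a flow with a forcing term, as we do. We need control of the slope of the cone, of the shape away from the singular set, and of the dependence on a parameter, so we give full proofs of these steps. Finding a Type II singularity at a threshold value of a parameter goes back to \cite{AAG}.

\medskip

In Section \ref{sec-nbhd} we describe the flow near a Type I cylindrical singularity, and in Section \ref{sec-stable} we prove Theorem \ref{thm-stable} and Corollary \ref{cor-open}. Section \ref{sec-conical} constructs the Type I flows needed for Theorem \ref{thm-unstable}, which is proved in Section \ref{sec-unstable}.

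\section{Almost cylindrical neighborhoods of Type I singularities}\label{sec-nbhd}

For a hypersurface $N$ let $\cF_{x,r}(N)=(4\pi r^2)^{-n/2}\int_Ne^{-|y-x|^2/4r^2}\,dy$. By Huisken's formula \cite{Hu}, $\cF_{x,\sqrt{t_0-t}}(M_t)$ is nonincreasing in $t$. Its limit as $t\to t_0$ is the density at $(x,t_0)$. We use White's regularity theorem \cite{W05} in the following forms. All our sequences of flows have locally uniformly bounded Gaussian areas.
\begin{enumerate}
\item[(W1)] There is $\eps_*(n)>0$ such that the density is at least $1+\eps_*$ at singular points. At all other points it is at most $1$.
\item[(W2)] Suppose that a sequence of flows converges smoothly, with multiplicity one, for $t<t_0$, and that the limit has density at most $1$ at $(x,t_0)$. Then, on a fixed neighborhood of $(x,t_0)$ and for as long as the flows exist, $A$ and each of its derivatives are bounded uniformly along the tail of the sequence.
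\end{enumerate}
The density of $\cC_k$ is at most $\sqrt{2\pi/e}<7/4$ \cite{St}. So, by monotonicity, a cylindrical point $x_0$ has a radius $r_0>0$ with
\begin{equation}\label{eq-density}
\cF_{x,r}(M_t)\le 7/4\qquad\text{whenever } |x-x_0|,\ |t-T|,\ r\le r_0 .
\end{equation}
Since this is derived from a strict inequality at one time before $T$, it holds also for all sufficiently nearby flows, for as long as they exist.

The first lemma is well known, see for instance \cite{Ma}.

\begin{lemma}\label{lem-mult}
The tangent flows of a Type I flow are smooth and properly embedded, and the rescalings converge to them smoothly with multiplicity one.
\end{lemma}

\begin{proof}
Suppose $|A|\le C_0/\sqrt{T-t}$. Fix $t_2<T$ and put $s=\sqrt{T-t_2}/C_0$. Minimize $|F(p,t)-F(q,t)|$ over all $t\le t_2$ and all $p,q$ with intrinsic distance $d_t(p,q)\ge s$. By the proof of the avoidance principle, the minimum is attained where $t=0$ or where $d_t(p,q)=s$. In the first case it is at least $c(M_0)s$. In the second it is at least $s/2$, because $|A|\le1/s$. Hence the rescaled flows satisfy uniform curvature and chord-arc bounds, which implies the lemma.
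\end{proof}

\begin{definition}
At a point where $A\ne0$ we set
\[
\omega=\min_{\Pi,\pm}\Big|\frac{A}{|A|}\pm\frac{\Pi}{|\Pi|}\Big|+\frac{|\nabla A|}{|A|^2}+\frac{|\nabla^2A|}{|A|^3},
\]
where $\Pi$ runs over the nonzero orthogonal projections of the tangent space. Where $A=0$ we set $\omega=\infty$.
\end{definition}

This quantity is scale invariant and vanishes on each $\cC_k$. Fix $\eps_0=\eps_0(n)\le 1/(2\sqrt n)$ so small that on $\{\omega\le\eps_0\}$ the rank $n-k$ of the minimizing $\Pi$ is unique. We call $k$ the \emph{type} of the point. It is locally constant on $\{\omega\le\eps_0\}$, and $|H|\ge|A|/2$ there. From $\partial_t|A|^2=2\langle A,\Delta A\rangle+2|A|^4$ we get
\begin{equation}\label{eq-ode}
\big|\nabla|A|^{-1}\big|\le\omega,\qquad \big|\partial_t|A|^{-2}+2\big|\le2\sqrt n\,\omega .
\end{equation}
In particular $-3\le\partial_t|A|^{-2}\le-1$ where $\omega\le\eps_0$. Integrating this, and using $|H|\le\sqrt n|A|$, gives the following.

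\begin{lemma}\label{lem-traj}
Suppose that $\omega\le\eps_0$ along the trajectory $\{p\}\times[t_1,t_2)$. Then along it the type is constant, $|A|$ increases, and $|A|^2\le1/(t_2-t)$. The curve $F(p,\cdot)$ has length at most $2\sqrt{n(t_2-t_1)}$.

Consequently, if $\omega\le\eps_0$ in $B_R\times[t_1,t_2)$, then a trajectory that meets $B_{R'}$ during $[t_1,t_2)$, with $R'+2\sqrt{n(t_2-t_1)}<R$, stays in $B_R$ throughout $[t_1,t_2)$.
\end{lemma}

\begin{lemma}\label{lem-rigid}
A smooth, connected, properly embedded flow on $(-\infty,0)$ with $\omega\le\eps_0$ everywhere is a round shrinking sphere or cylinder.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-traj}, $|A|^2\le1/|t|$. Orient the flow so that $H>0$, and let $\lambda_1\le\dots\le\lambda_n$ be the principal curvatures. We show that $\lambda_1\ge0$, following \cite{W03,HK}.

Suppose that $m=\inf\lambda_1/H<0$. Note that $m\ge-2$. Take points at which $\lambda_1/H\to m$, and rescale so that $|A|=1$ there. By \eqref{eq-ode}, $\frac12\le|A|\le2$ on intrinsic backward parabolic neighborhoods of a fixed size. So we obtain a smooth local limit flow, on which $S=A-mHg$ is nonnegative and has a null vector at the base point. This tensor solves $\nabla_tS=\Delta S+|A|^2S$. By Hamilton's strong maximum principle \cite{Ha}, its kernel is nontrivial and parallel at slightly earlier times. A plane spanned by a vector in the kernel and a vector orthogonal to the kernel then has zero sectional curvature. So $\lambda_1\lambda_n=0$, which contradicts $\lambda_1=mH<0<\lambda_n$.

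Thus each time slice bounds a convex domain. Lynch \cite[Theorem 1.1]{Ly} proved that a convex ancient flow with $|A|^2\le C/|t|$ is a static hyperplane or a round shrinking sphere or cylinder. Since $A\neq0$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-blowup}
Let $M^i_t$ be closed embedded flows on $[-R_i,0)$, where $R_i\to\infty$. Suppose that for each $R$ and all large $i$ we have $\omega\le\eps_0$ in $B_R\times[-R,-1/R]$, and $\cF_{x,r}(M^i_t)\le7/4$ for $|x|,r,|t|\le R$.
\begin{enumerate}
\item[(a)] A subsequence converges smoothly for $t<0$, with multiplicity one, to a static hyperplane, a round shrinking sphere or cylinder, or the empty flow.
\item[(b)] Suppose also that the flows are smooth up to $t=0$, and that there are points $p_i$ with $F_i(p_i,0)=0$, $|A|(p_i,0)=1$, and $\omega\le\eps_0$ along $\{p_i\}\times[-1,0)$. Then $\omega(p_i,0)\to0$.
\end{enumerate}
\end{lemma}

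\begin{proof}
By Lemma \ref{lem-traj} we have $|A|^2\le2/|t|$ on each compact subset of $\{t<0\}$, for large $i$. So a subsequence converges smoothly. The Gaussian areas of the limit are at most $7/4<2$, so it is embedded and has multiplicity one. By \eqref{eq-ode}, each of its components is either flat or satisfies $\omega\le\eps_0$ everywhere, and in the second case Lemma \ref{lem-rigid} applies. Every component contributes at least $1$ to $\lim_{t\to-\infty}\cF_{0,\sqrt{-t}}$, so there is at most one. This proves (a).

In (b) we have $1+|t|\le|A|^{-2}\le1+3|t|$ along the trajectory of $p_i$, and this trajectory stays in a bounded set. So every limit is a shrinking sphere or cylinder that is still smooth at $t=0$. By (W2) the convergence is smooth near the origin up to $t=0$, and hence $\omega(p_i,0)\to0$.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{prop-nbhd}
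Let $x_0$ be a locally Type I singular point that is cylindrical of type $k$. Then $\omega(p,t)\to0$ and $|A|(p,t)\to\infty$ as $(F(p,t),t)\to(x_0,T)$, and all points of the flow sufficiently near $(x_0,T)$ have type $k$.
\end{proposition}

\begin{proof}
Translate $(x_0,T)$ to $(0,0)$, so that $|A|\le C_0/\sqrt{-t}$ nearby. Let $M^j$ be rescalings by factors $\lambda_j\to\infty$ that converge to $\cC_k$, and fix $0<\eps\le\eps_0$. Choose $L_j\to\infty$ so slowly that $L_j/\lambda_j\to0$ and the following holds for $M^j$. All points in $B_{3L_j}\times[-L_j,-1]$ have $\omega<\eps$ and type $k$, and those at time $-1$ have $|A|\ge\frac12$. Consider the regions
\[
\cP_j=\big\{(x,t):\ -1\le t<0,\ |x|\le L_j(1+\sqrt{-t})\big\}.
\]
Points move with speed at most $\sqrt nC_0/\sqrt{-t}$. So for large $j$, a trajectory through a point of $\cP_j$ lies in $\cP_j$ at all earlier times $t\ge-1$.

We claim that $\omega<\eps$ in $\cP_j$ for large $j$. Otherwise, along a subsequence, there is a first time $t_j$ and a point $p_j$ with $(F_j(p_j,t_j),t_j)\in\cP_j$ and $\omega(p_j,t_j)\ge\eps$. Put $r_j=|A|^{-1}(p_j,t_j)$. Lemma \ref{lem-traj} gives $r_j\le2$, and the Type I bound gives $\sqrt{-t_j}\le C_0r_j$. Hence, if $t\le t_j-r_j^2/R$, then
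\[
\sqrt{-t}-\sqrt{-t_j}\ \ge\ r_j\Big(\sqrt{C_0^2+1/R}-C_0\Big).
\]
Since $L_j\to\infty$, it follows that for each fixed $R$ and large $j$ the set
\[
B_{Rr_j}\big(F_j(p_j,t_j)\big)\times\big[t_j-Rr_j^2,\ t_j-r_j^2/R\big]
\]
is contained in $\cP_j\cup\big(B_{3L_j}\times[-L_j,-1]\big)$. So $\omega<\eps$ on it. By \eqref{eq-density}, Lemma \ref{lem-blowup}(b) applies to $M^j$ rescaled by $r_j^{-1}$ about $(p_j,t_j)$. It gives $\omega(p_j,t_j)\to0$, a contradiction.

By Lemma \ref{lem-traj}, all points of $\cP_j$ have type $k$ and $|A|\ge\frac12$. In the original scale, $\cP_j$ is a backward neighborhood of $(x_0,T)$ on which $\omega<\eps$ and $|A|\ge\lambda_j/2$.
\end{proof}

We end the section with a converse to \cite[Theorem 1.5]{SS}. It is not needed later. Let $M_T$ be the set of $x$ for which $(x,T)$ lies in the closure of the spacetime track.

\begin{proposition}\label{prop-twosided}
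Let $0$ be a neckpinch with axis $e_1$. If $M_T$ accumulates at $0$ from both half-spaces $\{x_1>0\}$ and $\{x_1<0\}$, then $0$ is locally Type I.
\end{proposition}

\begin{proof}
We use two facts from \cite{CHH,CHHW}, see also \cite[Proposition 2.3]{SS}. First, near $(0,T)$ one of the closed regions $\Omega_t$ bounded by $M_t$ is strictly decreasing, with $H>0$. Second, the rescalings by the regularity scale about any points tending to $(0,T)$ subconverge smoothly to a sphere, or to a cylinder, bowl or ancient oval with axis $e_1$.

Call a point a \emph{tip} if its normal is parallel to $e_1$. By the second fact, the flow is strictly convex at each tip near $(0,T)$. Spheres, bowls and ovals have strictly convex tips, which persist under perturbation. So if there are no tips near $(0,T)$, then all the limits are cylinders. In that case $\omega\to0$, and Lemma \ref{lem-traj} gives the Type I bound.

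Write $x=(x_1,x')$. Choose a small $r$ and a time $t_0<T$ such that, in $D=\{|x_1|\le r,\ |x'|\le r\}$, the region $\Omega_{t_0}$ is $C^1$-close to $\{|x'|\le r/2\}$. Choose $q^\pm\in M_T$ in the interior of $D$ with $q_1^-<0<q^+_1$. Then $q^\pm\in\Omega_t$ for all $t\in[t_0,T)$. Suppose that there is a first time $t_*\in(t_0,T)$ at which a tip lies in $D\cap\{q_1^-\le x_1\le q_1^+\}$. Tips persist backward in time, so it lies on one of the two end discs, say on $D\cap\{x_1=q_1^+\}$.

For $t_0\le t<t_*$ this disc meets $M_t$ transversally, and hence in a connected set. As $t\uparrow t_*$, the intersection has a component that collapses to the tip, so the whole intersection does. Thus $\Omega_t$ misses the disc for $t>t_*$. This contradicts $q^+\in\Omega_t$.
\end{proof}

\section{Stability of Type I cylindrical singularities}\label{sec-stable}

We begin with the local version of Theorem \ref{thm-stable}. It makes no assumption on the singular points outside the set $K$.

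\begin{theorem}\label{thm-local}
Let $K$ be a nonempty, open and closed subset of the singular set of $\{M_t\}$, consisting of locally Type I cylindrical points of type $k$. Let $\{M^i_t\}_{t\in[0,T_i)}$ be flows with $M^i_0\to M_0$ in $C^2$. Then $T_i\to T$. Moreover, for every $\eps>0$ there are a neighborhood $V$ of $K$ and $\tau>0$ such that, for large $i$,
\[
(T_i-t)|A|^2\le\tfrac12+\eps\qquad\text{on } M^i_t\cap V,\quad T-\tau\le t<T_i,
\]
and all singular points of $M^i$ in $V$ are cylindrical of type $k$.
\end{theorem}

\begin{proof}
By continuous dependence, $\liminf T_i\ge T$ and $M^i\to M$ smoothly for $0<t<T$. Fix $0<\eps'\le\eps_0$, and let $V_r$ be the open $r$-neighborhood of $K$. By Proposition \ref{prop-nbhd} and compactness we can choose $r$ so that $V_{2r}$ contains no singular points besides $K$, and so that all points of the flow in $V_{2r}\times[T-r^2,T)$ have $\omega\le\eps'/2$, $|A|\ge1$ and type $k$.

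\begin{claim}\label{claim-good}
There is $\eta>0$ such that, for large $i$, the flow $M^i$ has $\omega<\eps'$ in $\overline V_r\times[T-r^2,\min\{T_i,T+\eta\})$.
\end{claim}

\begin{proof}
Otherwise, along a subsequence, there are first times $t_i\ge T-r^2$ and points $p_i$ with $x_i=F_i(p_i,t_i)\in\overline V_r$ and $\omega(p_i,t_i)\ge\eps'$, such that $(x_i,t_i)\to(x,t)$ and $t\le T$. If $t<T$, smooth convergence gives $\limsup\omega(p_i,t_i)\le\eps'/2$. The same is true if $t=T$ and $x\notin K$. Indeed, (W2) then bounds the time derivatives of $A$, $\nabla A$ and $\nabla^2A$ near $(x,T)$, so we may compare with a fixed time slightly before $T$. Hence $t=T$ and $x\in K$.

Fix $s<T$ close to $T$. By Lemma \ref{lem-traj}, for large $i$ the trajectory of $p_i$ stays in $B_{3\sqrt{n(T-s)}}(x)\subset V_r$ during $[s,t_i]$, and $|A|$ increases along it. So $\liminf|A|(p_i,t_i)$ is at least the infimum of $|A|$ over $M_s\cap B_{3\sqrt{n(T-s)}}(x)$. Letting $s\to T$ and using Proposition \ref{prop-nbhd}, we find $|A|(p_i,t_i)\to\infty$.

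Rescale $M^i$ by $|A|(p_i,t_i)$ about $(x_i,t_i)$. Since $x$ is an interior point of $V_r$, the choice of $t_i$ and \eqref{eq-density} give the hypotheses of Lemma \ref{lem-blowup}(b). So $\omega(p_i,t_i)\to0$, a contradiction.
\end{proof}

Let $0<\eta'<\eta$ be small. By Proposition \ref{prop-nbhd} there are $p$ and $s\in(T-r^2,T)$ with $F(p,s)\in V_{r/2}$ and $|A|^{-2}(p,s)<\eta'$. The same holds on $M^i$ for large $i$. If $T_i\ge s+\eta'$, then Claim \ref{claim-good} and Lemma \ref{lem-traj} keep this trajectory in $V_r$ during $[s,s+\eta')$ and give $|A|^{-2}(p,s)\ge\eta'$. Hence $T_i<T+\eta'$, and we conclude that $T_i\to T$.

Now let $V=V_{r/2}$ and $\tau=r^2/(64n)$. For large $i$, a trajectory of $M^i$ that meets $V$ during $[T-\tau,T_i)$ stays in $V_r$ during this whole interval. It has type $k$, by smooth convergence at time $T-\tau$. Integrating \eqref{eq-ode} along it up to time $T_i$ gives
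\[
|A|^{-2}\ge(2-2\sqrt n\,\eps')(T_i-t).
\]
This is the stated bound if $\eps'$ is small.

Finally, by (W2) the singular points of $M^i$ in $V$ approach $K$ as $i\to\infty$, so \eqref{eq-density} holds near them. Lemma \ref{lem-blowup}(a) therefore applies to the rescalings about such a point. By (W1) the tangent flow is neither empty nor a hyperplane. So it is a multiplicity one sphere or cylinder, and its type is $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
By Proposition \ref{prop-nbhd}, the singular points of each type form an open and closed subset of the singular set. Given any flows with $M^i_0\to M_0$ in $C^2$, apply Theorem \ref{thm-local} to each of these subsets. Note that $V$ and $\tau$ depend only on $\{M_t\}$ and $\eps$. Since $T_i\to T$, (W2) bounds the curvature of $M^i$ up to time $T_i$ outside any given neighborhood of the singular set of $\{M_t\}$. After decreasing $\tau$, (i)--(iii) hold for all large $i$. As the sequence was arbitrary, this proves the theorem.
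\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-open}]
By Lemma \ref{lem-mult}, each tangent flow at a singular point is given by a smooth embedded shrinker with multiplicity one, and by (W1) it is not flat. If $M_0$ is mean convex, the shrinker has $H\ge0$, so it is a round sphere or cylinder \cite[Theorem 0.17]{CM}. If $M_0$ is a $2$-sphere, any two loops in the shrinker have intersection number zero mod $2$. By Brendle's theorem \cite{Br}, a properly embedded shrinker in $\R^3$ with this property is a plane, a round sphere or a round cylinder. In both cases Theorem \ref{thm-stable} applies.
\end{proof}

\section{Type I singularities with a steep conical profile}\label{sec-conical}

From now on $n\ge3$. We write points of $\R^{n+1}$ as $(y,x)$, where $y\in\R^2$ and $x=(z,h)\in\R^{n-2}\times\R$. The group $G=O(2)\times O(n-2)$ acts on $y$ and $z$. The hypersurfaces $\{|y|=u(x,t)\}$ move by mean curvature if and only if
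\begin{equation}\label{eq-graph}
u_t=g^{ij}(Du)u_{ij}-\frac1u,\qquad g^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2}.
\end{equation}
Put $\xi=(|z|-1,h)\in\R^2$. For functions of $(\xi,t)$, and with derivatives taken in $\xi$, the equation becomes
\begin{equation}\label{eq-forced}
u_t=g^{ij}(Du)u_{ij}-\frac1u+\frac{n-3}{1+\xi_1}\,u_1 .
\end{equation}
The singular set of our flows will be the orbit $\Gamma=\{y=0,\ \xi=0\}$.

If the last term in \eqref{eq-forced} is dropped, then $u_0(\xi,t)=\sqrt{-t}\,U(|\xi|/\sqrt{-t})$ is a solution provided that
\begin{equation}\label{eq-shrinker}
\frac{U''}{1+U'^2}+\Big(\frac1r-\frac r2\Big)U'+\frac U2-\frac1U=0 .
\end{equation}
The line $U=r$ solves this equation and corresponds to the minimal cone over the Clifford torus. We need a smooth solution whose asymptotic cone is steeper.

\begin{lemma}\label{lem-shrinker}
There is a positive solution of \eqref{eq-shrinker} on $[0,\infty)$ with $U'(0)=0$ and $U'$ bounded, such that $U(r)/r\to a>1$ as $r\to\infty$.
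\end{lemma}

\begin{proof}
Consider the solution with $U(0)=\alpha\in(0,\sqrt2]$ and $U'(0)=0$. It depends continuously on $\alpha$, the function $U(|\xi|)$ is smooth, and $U''(0)>0$ if $\alpha<\sqrt2$. If we parametrize its graph by arclength, the tangent angle satisfies
\begin{equation}\label{eq-angle}
\dot\theta=\Big(\frac r2-\frac1r\Big)\sin\theta-\Big(\frac U2-\frac1U\Big)\cos\theta .
\end{equation}
The lines $r=\sqrt2$, $U=\sqrt2$ and $U=r$ are solution curves, so no other solution curve is tangent to them. Put $\mu=U/r$, $w=rU'-U=r^2\mu'$ and $\kappa=U''/(1+U'^2)$. Then $w'=rU''$, and
\begin{align}
r\kappa&=\Big(\frac r2-\frac1r\Big)w+\frac1\mu-\mu,\label{eq-kappa}\\
\kappa'&=\Big(\frac r2-\frac1r\Big)(1+U'^2)\,\kappa+U'\Big(\frac1{r^2}-\frac1{U^2}\Big).\label{eq-kappaprime}
\end{align}
Let $\cB$ be the set of $\alpha\in(0,\sqrt2)$ for which there are $0<r_1<r_2$ with
\[
U'>0\text{ on }(0,r_1],\qquad \mu(r_1)=1,\qquad w>0\text{ on }[r_1,r_2),\qquad w(r_2)=0 .
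\]
For such a solution, $\mu>1$ and $U'>1$ on $(r_1,r_2]$. By \eqref{eq-kappa} the zero of $w$ at $r_2$ is simple, so $\cB$ is open. If $\kappa$ were positive at a point of $[r_1,r_2]$, it would stay positive up to $r_2$ by \eqref{eq-kappaprime}, and $w$ could not vanish there. Together with \eqref{eq-kappa} at $r_1$, this gives
\begin{equation}\label{eq-concave}
U''\le0\ \text{ on }[r_1,r_2],\qquad r_1\le\sqrt2 .
\end{equation}

Next we show that $\cB$ contains all small $\alpha$. As $\alpha\to0$, the functions $U(\alpha r)/\alpha$ converge to the solution of $W''/(1+W'^2)+W'/r=1/W$ with $W(0)=1$ and $W'(0)=0$. This is the profile of a minimal hypersurface studied by Alencar \cite{Al}. For $\mu=W/r$ and $p=W'$ we have
\[
r\mu'=p-\mu,\qquad rp'=(1+p^2)\Big(\frac1\mu-p\Big).
\]
In particular $p>0$ for $r>0$. The function $\mu-\log\mu+\int_1^p\frac{s-1}{1+s^2}\,ds$ is proper, and its derivative with respect to $\log r$ is $-(\mu-1)^2/\mu-(p-1)^2$. So $(\mu,p)\to(1,1)$ as $r\to\infty$. The eigenvalues at this equilibrium are $(-3\pm i\sqrt7)/2$, so the orbit spirals into it. Hence $\mu$ crosses $1$ upward, and afterwards $\mu'$ vanishes. As above, these conditions are open, so they hold for small $\alpha$.

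For $\alpha$ near $\sqrt2$ we have $U'<1$ on $[0,\sqrt2]$, and so $\alpha\notin\cB$ by \eqref{eq-concave}. Therefore $\alpha_*=\sup\cB$ lies in $(0,\sqrt2)\setminus\cB$. Take $\alpha_j\in\cB$ with $\alpha_j\to\alpha_*$ and $r_1(\alpha_j)\to r_1$. The graphs over $[0,r_1(\alpha_j)]$ are increasing arcs in the square $[0,\sqrt2]^2$. They converge to an initial arc of the solution curve for $\alpha_*$, which ends at $(r_1,r_1)$ and has $0\le\theta\le\pi/2$.

If $\theta=\pi/2$ at a point of this arc, then $r<\sqrt2$ there by non-tangency. Then \eqref{eq-angle} gives $\theta>\pi/2$ just before, which is impossible. In the same way $\theta\neq0$ after the initial point. So the solution for $\alpha_*$ has $0<U'<\infty$ on $(0,r_1]$, and $w(r_1)>0$ by non-tangency to the diagonal.

Since $\alpha_*\notin\cB$, we have $w>0$ for as long as the solution exists beyond $r_1$. By continuous dependence and \eqref{eq-concave}, also $U''\le0$ there. Hence $1<U'\le U'(r_1)$, and the solution exists for all $r$. Finally, $\mu$ increases from $\mu(r_1)=1$ and is bounded by $U'$, so it converges to some $a>1$.
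\end{proof}

Fix this solution, and let $\Sigma=\{|y|=U(|\xi|)\}\subset\R^4$ be the corresponding shrinker. Put $\rho=\sqrt{|\xi|^2-t}$. Then $c\rho\le u_0\le C\rho$ and $|Du_0|\le C$, so interior parabolic estimates give
\begin{equation}\label{eq-u0}
|D^j\partial_t^lu_0|\le C_{j,l}\,\rho^{1-j-2l}.
\end{equation}
Away from $\xi=0$, the function $u_0$ therefore extends smoothly to $t=0$, with $u_0(\xi,0)=a|\xi|$. The linearization at $u_0$ of the first two terms on the right of \eqref{eq-forced} is
\[
L_0v=g^{ij}(Du_0)v_{ij}+\frac{\partial g^{ij}}{\partial p_l}(Du_0)\,(u_0)_{ij}\,v_l+\frac v{u_0^2}.
\]

We work on a time interval $[-\epsilon,0)$ with weighted parabolic H\"older norms of exponent $\frac12$. For $j\in\{0,1,2\}$ and $\gamma\in\R$ let
\[
\|v\|_{j,\gamma}=\sup_X\ \rho(X)^{-\gamma}\,\|v\|_{C^{j+1/2}} .
\]
The norm on the right is taken on the part of the domain in the parabolic ball of radius $\rho(X)/8$ about $X$, after rescaling this ball to unit size. For $j=1$ it is the $C^{1/2}$ norm of $v$ and $Dv$.

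Let $1<\beta<2$ and $\Lambda\ge2$. If $v(\cdot,-\epsilon)$ is supported in $\{|\xi|\le\Lambda\sqrt\epsilon\}$, then
\begin{equation}\label{eq-gain}
\|v\|_{1,1}\le C\epsilon^{(\beta-1)/2}\|v\|_{2,\beta}.
\end{equation}
This is clear where $\rho\le4\Lambda\sqrt\epsilon$. On the other balls $v$ vanishes initially, and the rescaled time interval has length at most $C\epsilon/\rho^2$. Interpolation then gains a factor $C\sqrt\epsilon/\rho$, and $\rho^{\beta-2}\sqrt\epsilon\le C\epsilon^{(\beta-1)/2}$.

\begin{lemma}\label{lem-linear}
There are $\beta\in(1,2)$, constants $C$ and $\Lambda$, and a finite-dimensional space $\mathcal V\subset C_c^\infty(B_\Lambda)$ with the following property. For each $\epsilon>0$ there is a linear operator $P_0$ on functions on $\R^2\times[-\epsilon,0)$ with
\[
(\partial_t-L_0)P_0f=f,\qquad \|P_0f\|_{2,\beta}\le C\|f\|_{0,\beta-2},\qquad (P_0f)(\sqrt\epsilon\,\cdot\,,-\epsilon)\in\mathcal V .
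\]
\end{lemma}

\begin{proof}
By scaling we may take $\epsilon=1$ and $\|f\|_{0,\beta-2}=1$. On each interval $[-1,t']$ with $t'<0$, both $f$ and the coefficients of $L_0$ are bounded. So for initial data in $C_c^\infty$ the equation has a unique solution $v$ that is bounded on these intervals. We have to choose the initial data.

Write $v=\sqrt{-t}\,\phi(\xi/\sqrt{-t},\tau)$ with $\tau=-\log(-t)$. Then
\[
\phi_\tau=\cL\phi+\tilde f,\qquad |\tilde f|\le Ce^{-\gamma\tau},\qquad \gamma=(\beta-1)/2,
\]
where $\cL$ is the linearization of the rescaled flow at $\Sigma$. In terms of the normal component $\phi/\sqrt{1+|DU|^2}$, it is the operator $\Delta_\Sigma-\frac12X\cdot\nabla+|A|^2+\frac12$. Since $|A|$ is bounded, $\cL$ is self-adjoint, bounded above and has discrete spectrum in the Gaussian $L^2$ space of $\Sigma$.

Choose $\beta$ so that $-\gamma$ is not an eigenvalue. Let $\Pi$ be the finite rank projection onto the eigenspaces with eigenvalues greater than $-\gamma$. By density there is a space $\mathcal V\subset C_c^\infty(\R^2)$ that $\Pi$ maps isomorphically onto the range of $\Pi$. Let $\phi(0)\in\mathcal V$ be given by
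\[
\Pi\phi(0)=-\int_0^\infty e^{-s\cL}\,\Pi\tilde f(s)\,ds .
\]
Then $\Pi\phi(\tau)=-\int_\tau^\infty e^{(\tau-s)\cL}\Pi\tilde f(s)\,ds$. By Duhamel's formula, both $\Pi\phi$ and $(1-\Pi)\phi$ are $O(e^{-\gamma\tau})$ in $L^2$. Local parabolic estimates now give, for every $\Lambda$,
\begin{equation}\label{eq-inner}
|v|\le C_\Lambda|t|^{\beta/2}\qquad\text{on }\{|\xi|\le\Lambda\sqrt{-t}\}.
\end{equation}

In the complementary region we use the barrier $\Phi=|\xi|^\beta+Bt|\xi|^{\beta-2}$. By \eqref{eq-u0},
\[
(\partial_t-L_0)\Phi\ge\big(B-C-CB\Lambda^{-2}\big)|\xi|^{\beta-2}\qquad\text{on }\{|\xi|\ge\Lambda\sqrt{-t}\}.
\]
Choose $B$ and then $\Lambda$ so large that, on this region, $(\partial_t-L_0)\Phi\ge\rho^{\beta-2}$ and $\Phi\ge|\xi|^\beta/2$, and so that $\mathcal V\subset C_c^\infty(B_\Lambda)$. By \eqref{eq-inner} we have $|v|\le C\Phi$ on the parabolic boundary of the region. The maximum principle gives the same bound inside. So $|v|\le C\rho^\beta$ everywhere, and the Schauder estimates complete the proof.
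\end{proof}

We now fix $b\in(1,a)$, and $0<d\le1/10$ so small that
\begin{equation}\label{eq-d}
(n-3)\,b^2\frac d{1-d}\le b^2-1 .
\end{equation}
Let $N=\{|y|=u_N(x)\}$, where $u_N=\sqrt{4-|x|^2}$ for $|\xi|\ge5d$, $u_N=a|\xi|$ for $|\xi|\le4d$, and $u_N$ is a smooth positive function of $\xi$ for $0<|\xi|\le 5d$. Thus $N$ is the sphere of radius $2$ with a conical dent that reaches $\Gamma$.

\begin{proposition}\label{prop-typeI}
Let $N^\sigma$, $\sigma\in[0,1]$, be the images of $N$ under a smooth $G$-equivariant ambient isotopy supported in $\{|\xi|>5d\}$. For all small $\epsilon>0$ there are $G$-invariant flows of embedded spheres $\{M^\sigma_t\}_{t\in[-\epsilon,0)}$ with the following properties.
\begin{enumerate}
\item[(i)] $M^\sigma_{-\epsilon}$ depends continuously on $\sigma$ in $C^\infty$. As $\epsilon\to0$ it converges to $N^\sigma$, smoothly away from $\Gamma$ and as a measure, uniformly in $\sigma$.
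\item[(ii)] $M^\sigma$ is of Type I, with singular time $0$ and singular set $\Gamma$. Its tangent flows there are given by $\Sigma\times\R^{n-3}$.
\item[(iii)] In $\{|\xi|\le d\}$ it is a smooth graph $|y|=u(\xi,t)>0$, and $\lim_{t\to0}u(\xi,t)\ge b|\xi|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We parametrize $N^\sigma$ equivariantly over the round sphere $\mathbb S^n$ of radius $2$, keeping $x$ and $y/|y|$ fixed on $\{|\xi|\le5d\}$. On $\{|\xi|\le4d\}$ we replace the function $a|\xi|$ by $\chi u_0+(1-\chi)a|\xi|$. Here $\chi(\xi)$ is a cutoff function supported in this set and equal to $1$ for $|\xi|\le3d$. This gives smooth embeddings $\tilde F^\sigma_t$ for small $t<0$. Let $Y^\sigma$ be an equivariant transversal vector field along them, smooth in $\sigma$, independent of $t$, and equal to $(y/|y|,0)$ for $|\xi|\le4d$.

For a $G$-invariant function $v$ on $\mathbb S^n\times[-\epsilon,0)$, the images of $\tilde F^\sigma_t+vY^\sigma$ move by mean curvature if and only if $v$ solves a quasilinear parabolic equation
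\begin{equation}\label{eq-v}
(\partial_t-L)v=E+Q(v).
\end{equation}
Here $L$ is the linearization at $v=0$, and $E$ is the error of $\tilde F^\sigma$. The remainder has the form $Q(v)=Q_1(v,\nabla v)\cdot\nabla^2v+Q_2(v,\nabla v)$, where $Q_1$ vanishes to first order and $Q_2$ to second order at zero. Away from $\xi=0$ all coefficients are smooth up to $t=0$. For $|\xi|\le3d$, \eqref{eq-v} is equation \eqref{eq-forced} for $u=u_0+v$, so that
\[
L=L_0+\frac{n-3}{1+\xi_1}\,\partial_1,\qquad E=\frac{n-3}{1+\xi_1}\,\partial_1u_0 .
\]

We use the weighted norms on $\mathbb S^n\times[-\epsilon,0)$ with $\min\{\rho,d\}$ in place of $\rho$. Constants are independent of $\epsilon$ and $\sigma$. Since $\beta<2$, \eqref{eq-u0} gives $\|E\|_{0,\beta-2}\le C\|E\|_{0,0}\le C_1$. For $|\xi|\le3d$, the term $Q(v)$ consists of
\[
\big[g^{ij}(Du_0+Dv)-g^{ij}(Du_0)\big]v_{ij},
\]
a quadratic expression in $Dv$ multiplied by $D^2u_0$, and $-v^2/(u_0^2(u_0+v))$. So by \eqref{eq-u0}, if $\|v\|_{1,1}$ and $\|v'\|_{1,1}$ are small, then
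\begin{equation}\label{eq-Q}
\begin{split}
\|Q(v)-Q(v')\|_{0,\beta-2}\le{}& C\big(\|v\|_{1,1}+\|v'\|_{1,1}\big)\|v-v'\|_{2,\beta}\\
&+C\big(\|v\|_{2,\beta}+\|v'\|_{2,\beta}\big)\|v-v'\|_{1,1}.
\end{split}
\end{equation}

Next we construct an approximate right inverse of $\partial_t-L$. Let $L_1$ be a $G$-invariant uniformly elliptic operator on $\mathbb S^n$ that equals $L$ for $|\xi|\ge d/2$ and whose coefficients are smooth in $\sigma$ and up to $t=0$. Let $P_1$ be the solution operator of $\partial_t-L_1$ with zero data at time $-\epsilon$. Choose cutoff functions of $\xi$ as follows:
\begin{itemize}
\item $\chi_0=1$ for $|\xi|\le d$, with support in $\{|\xi|<2d\}$;
\item $\hat\chi_0=1$ for $|\xi|\le2d$, with support in $\{|\xi|<3d\}$;
\item $\hat\chi_1=1$ for $|\xi|\ge d$, with support in $\{|\xi|>d/2\}$.
\end{itemize}
Put
\[
Pf=\hat\chi_0\,P_0(\chi_0f)+\hat\chi_1\,P_1\big((1-\chi_0)f\big).
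\]
Lemma \ref{lem-linear} and the Schauder estimates give $\|Pf\|_{2,\beta}\le C\|f\|_{0,\beta-2}$, and \eqref{eq-gain} applies to $Pf$. Moreover $(\partial_t-L)Pf=f+Rf$, where $Rf$ comes from $L-L_0$ and from the commutators with $\hat\chi_0$ and $\hat\chi_1$. These are first order operators with bounded smooth coefficients, applied to $P_0(\chi_0f)$ and $P_1((1-\chi_0)f)$. So \eqref{eq-gain} gives
\[
\|Rf\|_{0,\beta-2}\le C\|Rf\|_{0,0}\le C\epsilon^{(\beta-1)/2}\|f\|_{0,\beta-2}.
\]
Together with \eqref{eq-Q} and \eqref{eq-gain}, this shows that for small $\epsilon$ the map
\[
f\mapsto E-Rf+Q(Pf)
\]
is a contraction of the ball $\{\|f\|_{0,\beta-2}\le C_1+1\}$ of $G$-invariant functions. Its fixed point $f$ depends continuously on $\sigma$. The function $v=Pf$ solves \eqref{eq-v}, and
\begin{equation}\label{eq-vbound}
\|v\|_{2,\beta}\le C,\qquad \|v\|_{1,1}\le C\epsilon^{(\beta-1)/2}.
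\end{equation}

The initial value of $v$ is supported in $\{|\xi|\le\Lambda\sqrt\epsilon\}$ and lies in a rescaled copy of the finite-dimensional space $\mathcal V$. So it is smooth, and continuous in $\sigma$ in $C^\infty$. The initial hypersurface is therefore an embedded sphere, the flow is smooth and embedded, and (i) holds.

By \eqref{eq-u0} and \eqref{eq-vbound}, for $|\xi|\le3d$ the function $u=u_0+v$ satisfies $c\rho\le u\le C\rho$, $|Du|\le C$ and $|D^2u|\le C/\rho$. Hence $|A|\le C/\rho\le C/\sqrt{-t}$ there. Elsewhere $|A|$ is bounded. Since $|v|\le C\rho^\beta$ and $\beta>1$, the rescalings of $u$ about $(0,0)$ converge to $u_0$. This proves (ii). Finally, $u(\xi,0)\ge(a-C\epsilon^{(\beta-1)/2})|\xi|$, which gives (iii).
\end{proof}

\section{Instability of Type I singularities}\label{sec-unstable}

In this section we prove Theorem \ref{thm-unstable}. We first choose the family $N^\sigma$. It is obtained by growing a small mushroom on $N$, far from the dent.

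Let $\cQ=\{(s_1e_1,s_2e_1,h):s_1,s_2>0,\ h\in\R\}$. This is an open quarter of a three-dimensional subspace, and it meets each principal orbit of $G$ once, orthogonally. The \emph{profile} of a $G$-invariant set is its intersection with $\cQ$. Fix $q\in N\cap\cQ$ with $|\xi(q)|>5d$. Fix also bounded $G$-invariant open neighborhoods $W'\Subset W$ of $q$, such that $\overline W$ consists of principal orbits and lies in $\{|\xi|>5d\}$.

We use pseudolocality \cite{CY}: if the initial hypersurface is a single graph with bounded curvature in some ball, then the curvature stays bounded in a smaller ball for a definite time. Combined with the interior estimates of \cite{EH} and comparison with spheres, it gives $t_1,\eta_0>0$ with the following property. Let $\bar M_t$ be a flow that starts at a time $-\epsilon\in[-t_1,0]$ from a $G$-invariant hypersurface which, outside $\{|\xi|\le d/4\}\cup W'$, is $\eta_0$-close to $N$ in $C^2$. Then for $t\le t_1$, as long as the flow exists:
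\begin{enumerate}
\item[(P1)] The curvature is bounded outside $\{|\xi|\le d/2\}\cup W$. If the initial closeness holds in $W'$ too, then the curvature is also bounded in $W$.
\item[(P2)] In $\{d/2\le|\xi|\le d\}$ the flow is a graph $|y|=\bar u$ with $|D\bar u|\le2a$ and $\bar u\ge\frac{a+b}2|\xi|$.
\end{enumerate}
We take $t_1$ so small that, in addition, $\cF_{X,r}(N)<1+\eps_*/2$ for $X\in\overline W$ and $r^2\le2t_1$.

Let $\eta=1/(100n)$. Choose a smooth closed region $\Omega\subset\R^3$, obtained from a half-space by a compactly supported isotopy, with the following shape. In suitable Euclidean coordinates $\zeta$:
\begin{itemize}
\item $\Omega\cap B_1=\{\zeta_1^2+\zeta_2^2\le\eta^2\}\cap B_1$;
\item the disc $D=\{\zeta_3=0\}\cap B_{1/2}$ separates the $\frac1{10}$-neighborhood of $\Omega$;
\item $\Omega$ contains a unit ball on each side of $D$.
\end{itemize}
Take a chart of $\cQ$ at $q$ that flattens the profile of $N$ and whose differential at $q$ is an isometry. Scale the isotopy by a small factor $\ell$, transplant it to $\cQ$ by this chart, and extend it equivariantly. This gives a family $N^\sigma$ as in Proposition \ref{prop-typeI}, parametrized so that $N^1=N$ and $N^0$ carries the mushroom. As $\ell\to0$, we have $N^\sigma\to N$ as measures, uniformly in $\sigma$, and $\ell^{-1}(N^0-q)$ converges locally smoothly to a congruent copy of $\partial\Omega\times\R^{n-2}$.

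We choose first $\ell$, then $\epsilon$, and then $\delta>0$ small. Let $M^\sigma$ be the flows of Proposition \ref{prop-typeI}. Let $\bar M^{\sigma,\delta}$ be the flow that starts at time $-\epsilon$ from the outer parallel hypersurface of $M^\sigma_{-\epsilon}$ at distance $\delta$, and let $T(\sigma,\delta)$ be its first singular time. For small parameters, (P1) and (P2) apply to these flows, and
\begin{equation}\label{eq-gauss}
\cF_{X,r}\big(\bar M^{\sigma,\delta}_{-\epsilon}\big)<1+\eps_*\qquad\text{for }X\in\overline W,\quad t_1/2\le r^2\le2t_1 .
\end{equation}

The key point is that the conical singularity has disappeared.

\begin{claim}\label{claim-removed}
If $T(\sigma,\delta)\le t_1$, then all singular points of $\bar M^{\sigma,\delta}$ lie in $W$, and $T(\sigma,\delta)<t_1/2$. Moreover $T(1,\delta)>t_1$.
\end{claim}

\begin{proof}
Initially, the part of $\bar M^{\sigma,\delta}$ in $\{|\xi|\le d\}$ is a smooth graph $|y|=\bar u>u$, where $u$ is the function in Proposition \ref{prop-typeI}(iii). Consider any time interval $[-\epsilon,t^*)$, with $t^*\le\min\{t_1,T(\sigma,\delta)\}$, on which it remains a smooth positive graph. We show that $\bar u\ge\delta$ there.

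For $t<0$ the avoidance principle keeps the two flows at distance at least $\delta$, so $\bar u\ge u+\delta$. If $t^*>0$, it follows that
\[
\bar u(\xi,0)\ge b|\xi|+\delta\ge\underline u(\xi):=\sqrt{\delta^2+b^2|\xi|^2}.
\]
The function $\underline u$ is convex and radial, with $\underline u_r/r=b^2/\underline u$. So by \eqref{eq-d},
\[
g^{ij}(D\underline u)\underline u_{ij}-\frac1{\underline u}+\frac{n-3}{1+\xi_1}\underline u_1\ \ge\ \frac1{\underline u}\Big(b^2-1-\frac{(n-3)b^2|\xi|}{1-|\xi|}\Big)\ \ge\ 0\qquad\text{for }|\xi|\le d .
\]
Thus $\underline u$ is a static subsolution of \eqref{eq-forced}. For small $\delta$, (P2) gives $\bar u\ge\underline u$ on $\{|\xi|=d\}$. Hence $\bar u\ge\underline u\ge\delta$ for $0\le t<t^*$.

Differentiating \eqref{eq-graph}, we see that each derivative $\partial\bar u/\partial x_l$ solves a linear parabolic equation whose zeroth order coefficient is $\bar u^{-2}\le\delta^{-2}$. The maximum principle and (P2) therefore bound $|D\bar u|$, and interior estimates bound the higher derivatives. These bounds do not depend on $t^*$. So the graph property persists, with bounded curvature, up to time $\min\{t_1,T(\sigma,\delta)\}$.

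By (P1), if $T(\sigma,\delta)\le t_1$ then the singular points lie in $W$, and this cannot happen for $\sigma=1$. If $t_1/2\le T(\sigma,\delta)\le t_1$, then \eqref{eq-gauss} and monotonicity show that the density at the singular points is less than $1+\eps_*$. This contradicts (W1).
\end{proof}

\begin{claim}\label{claim-pinch}
$T(0,\delta)<t_1$.
\end{claim}

\begin{proof}
Rescale the flow by $\ell^{-1}$ about $q$, and shift the initial time to $0$. On a large ball the initial hypersurface is then as close as we wish to $\partial\Omega\times\R^{n-2}$. It suffices to show that the rescaled flow is not smooth on $[0,5\eta^2]$. Suppose that it is.

We use a hyperboloid barrier, as in \cite{Ec}. Extend the coordinates $\zeta$ to $\R^{n+1}$, and write $\zeta=(\zeta',\zeta'')$ with $\zeta'=(\zeta_1,\zeta_2)$. Along the flow, the function $f=|\zeta'|^2-\frac1{2n}|\zeta''|^2+t$ satisfies
\[
\Big(\frac d{dt}-\Delta\Big)f\le1-2+\frac{n-1}n<0 .
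\]
By comparison with spheres, the flow stays within distance $\sqrt{10n}\,\eta$ of the initial hypersurface. So $f<0$ at its points on $\partial B_{1/2}$. Initially $f\le4\eta^2$ at its points in $B_{1/2}$, and by the maximum principle this remains true. At time $5\eta^2$ the hypersurface therefore misses the disc $D\subset\{\zeta''=0\}$. The boundary of $D$ lies outside the enclosed region, so this region misses $D$ as well.

On the other hand, the flow is an equivariant isotopy, so the profile of the enclosed region is still connected. Near the mushroom it lies in the $\frac1{10}$-neighborhood of $\Omega$. By comparison with spheres it contains the centers of the two unit balls. Hence it meets $D$, a contradiction.
\end{proof}

\begin{claim}\label{claim-cyl}
If $T(\sigma,\delta)\le t_1$ and $\bar M^{\sigma,\delta}$ is of Type I, then all its singular points are cylindrical.
\end{claim}

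\begin{proof}
By Claim \ref{claim-removed} and symmetry, it suffices to consider a singular point in $\cQ$. By Lemma \ref{lem-mult}, a tangent flow there is given by a smooth embedded shrinker with multiplicity one. The shrinker is invariant under translations tangent to the orbit. So it has the form $\Sigma'\times\R^{n-2}$, where $\Sigma'\subset\R^3$ is a smooth limit of rescaled profiles of the flow. These profiles are open discs, because the hypersurfaces are equivariantly isotopic to the round sphere. Any two loops in $\Sigma'$ therefore have intersection number zero mod $2$. By \cite{Br} and (W1), $\Sigma'$ is a round sphere or cylinder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unstable}]
Fix a small $\delta$. The function $\sigma\mapsto T(\sigma,\delta)$ is lower semicontinuous, so the set $\{\sigma:T(\sigma,\delta)\le t_1\}$ is closed. By Claims \ref{claim-removed} and \ref{claim-pinch} it contains $0$ but not $1$. Let $\sigma_\delta$ be its largest element. By Claim \ref{claim-removed},
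\[
T(\sigma_\delta,\delta)<t_1/2,\qquad\text{while}\qquad T(\sigma,\delta)>t_1\ \text{ for }\sigma>\sigma_\delta .
\]
So the first singular time is discontinuous at $\sigma_\delta$. If $\bar M^{\sigma_\delta,\delta}$ were of Type I, this would contradict Claim \ref{claim-cyl} and Theorem \ref{thm-stable}(i). Hence it is of Type II.

Now choose $\delta_j\to0$ such that $\sigma_{\delta_j}$ converges to some $\sigma_*$. By Proposition \ref{prop-typeI}, the initial hypersurfaces of these Type II flows converge in $C^\infty$ to the embedded sphere $M^{\sigma_*}_{-\epsilon}$, whose flow is of Type I with singular time $0$. That flow has no singular point in $\overline W$. So (W2) and Claim \ref{claim-removed} give $\liminf_jT(\sigma_{\delta_j},\delta_j)>0$. Shifting time by $\epsilon$ completes the proof.
\end{proof}

\end{document}
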